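\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CP}{C_{\mathrm P}}
\newcommand{\CLS}{C_{\mathrm{LS}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Order statistics of random spectra]{Concentration inequalities for the
order statistics of random spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

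\begin{abstract}
We prove non-asymptotic variance and tail bounds for the ordered eigenvalues of
any self-adjoint polynomial in random and deterministic matrices. The joint law
of the random matrices need only satisfy a logarithmic Sobolev inequality and
have a log-density with bounded Hessian. No independence, invariance or limiting
spectrum is assumed. The number of eigenvalues above any level is then
sub-Gaussian with variance factor $O(\log n)$, an order that is attained by the
Gaussian Unitary Ensemble (\textsf{GUE}). For polynomials in independent
\textsf{GUE} matrices, this number may be centered at its free limit. The
empirical spectral distribution therefore converges at rate $(\log n)/n$ in
Kolmogorov distance, whatever the singularities of the limit. The main proof
applies the usual concentration inequalities at each of $O(\log n)$ scales.
\end{abstract}
\maketitle

\section{Introduction}

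This paper is about variance and tail bounds, at fixed dimension, for the order
statistics of the spectrum of a random matrix. Throughout,
$W=(W_1,\dots,W_m)$ is a tuple of random $n\times n$ matrices, $n\ge2$, all real
symmetric or all complex Hermitian. A \emph{self-adjoint polynomial} $P$ is a
finite sum of words $D_0W_{j_1}D_1\cdots W_{j_r}D_r$, with deterministic
$n\times n$ matrices $D_i$, whose values are Hermitian. The eigenvalues of $P(W)$
are $\lambda_{(1)}\ge\dots\ge\lambda_{(n)}$, and $N(t)$ is the number of those
that exceed $t$. Since $\lambda_{(k)}>t$ if and only if $N(t)\ge k$, bounds on
$N$ are bounds on order statistics.

Order statistics fluctuate much less than their Lipschitz constants suggest.
Boucheron and Thomas \cite{BT} found the correct orders for independent samples by
combining the entropy method with R\'enyi's representation (see also \cite{Tan}).
They pointed to eigenvalues as a harder instance of the same phenomenon, where
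Ledoux \cite{Led} had relied on the determinantal structure of the \textsf{GUE}.
For a \textsf{GUE} matrix with entries of unit variance, the Poincar\'e inequality
bounds the variance of the median eigenvalue by $1$. The true order is
$(\log n)/n$, and that of $\Var N(0)$ is $\log n$ \cite{Gus,Dal}. Can
concentration of measure produce such bounds when no exact representation is
available?

Arguments based on concentration give the right order for Lipschitz linear
statistics \cite{GZ}, but for $N(t)$ they have given fluctuations of order
$n^{1/3}$, up to logarithms \cite{BG}. Finer results come from local laws, which
rest on the stability of a self-consistent equation. For Wigner matrices they give
nearly optimal rigidity \cite{EYY}. The exact logarithmic order has since been
reached for Wigner matrices \cite{BLZ} and for one-cut $\beta$-ensembles
\cite{BMP}. Errors of order $n^\varepsilon$ are known under decay of correlations
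\cite{EKS}, for the anticommutator \cite{And2}, and in the bulk for polynomials
whose Dyson equation satisfies boundedness and stability conditions \cite{EKN}.
For an arbitrary polynomial in \textsf{GUE} matrices, Banna and Mai \cite{BM}
obtained a rate $n^{-\alpha}$ in Kolmogorov distance, with a small exponent that
depends on the degree.

We answer the question in the affirmative. Suppose that $W$ has density $e^{-V}$
with $\|\nabla^2V\|\le\beta$, Poincar\'e constant $\CP$ and logarithmic Sobolev
constant $\CLS$. We prove that, for every $P$, every $t$ and every $x>0$,
\begin{equation}\label{eq:main}
\begin{split}
\Var N(t)&\le C(\log n+\beta\CP),\\
\Prob\{|N(t)-\E N(t)|\ge x\}&\le2\exp\Big(-\frac{x^2}{C(\log n+\beta\CLS)}\Big).
\end{split}
\end{equation}
The constant $C$ depends only on $m$, the degree of $P$ and its number of words.
It does not depend on the matrices $D_i$. The hypotheses cover Gaussian matrices
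with any mean and any non-degenerate covariance, in which case $\beta\CLS$ is the
condition number. They also cover every multi-matrix Gibbs measure whose potential
is uniformly convex with bounded Hessian. As far as we know, \eqref{eq:main} is
new both for a single matrix in this generality and for general polynomials in
\textsf{GUE} matrices.

The proof borrows several ideas. We reveal $W$ through Gaussian noise of
decreasing size, which is a discrete form of Eldan's stochastic localization
\cite{Eld}. Each dyadic scale contributes $O(1)$ to the variance, as in Makarov's
theory of Bloch martingales \cite{Mak}. This is due to eigenvector delocalization,
which we obtain from a Schur complement and a small ball estimate, in the spirit
of \cite{ESY,APSSS}. Polynomials are handled by linearization \cite{HT,And1}.
Stability of an equation is never needed. Instead we use the invariance of $N(t)$
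under congruences, and choose a good congruence by a variant of operator scaling
\cite{Gur}.

Section~\ref{sec:count} establishes \eqref{eq:main} and its consequences for order
statistics (Theorems~\ref{thm:pencil} and~\ref{thm:order}).
Section~\ref{sec:assess} checks that the bounds are tight for central ranks, and
explains what they lose at extreme ranks. In Section~\ref{sec:gauss}, we show that
for polynomials in \textsf{GUE} matrices, $\E N(t)$ may be replaced by its free
limit (Theorem~\ref{thm:gue}).

\section{Order statistics and counting functions}\label{sec:count}

Let $\mathbb F$ be $\mathbb R$ or $\C$, and let $\mathcal E$ be the Euclidean
space of $m$-tuples of self-adjoint $n\times n$ matrices over $\mathbb F$, with
$|w|^2=\sum_j\tr w_j^2$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$
and $\|\cdot\|_2$. Scalars are identified with multiples of the identity, and
$\im X=(X-X^*)/2\ii$. The constants $\CP\le\CLS$ of a probability measure are the
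smallest ones such that $\Var f\le\CP\E|\nabla f|^2$ and
$\Ent f^2\le2\CLS\E|\nabla f|^2$ for all Lipschitz $f$. We use the following
classical facts (see \cite{BGL}, and \cite[Lemma 2.2]{BG} for the first bound).

\begin{thm}\textsf{(Functional inequalities.)}\label{thm:classical}
If $f$ is $1$-Lipschitz, then
\[
\Prob\{|f-\E f|\ge x\}\le6e^{-x/\sqrt{\CP}},\qquad
\log\E e^{\theta(f-\E f)}\le\CLS\theta^2/2 .
\]
Both constants are subadditive under convolution. A density $e^{-U}$ with
$\nabla^2U\succeq\alpha>0$ has $\CLS\le1/\alpha$.
\end{thm}

From now on $W$ has density $e^{-V}$ on $\mathcal E$, with $V$ of class $C^2$,
$\|\nabla^2V\|\le\beta$ and $\CP<\infty$. The products $\beta\CP$ and $\beta\CLS$
do not change when $W$ is rescaled. \emph{We therefore take $\beta=1$ in the
auxiliary statements and in all proofs of this section.} The letters $c,C$ denote
positive constants that depend only on $m$ and on the integer $d$ introduced
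below.

\begin{dfn}\textsf{(Scale.)}
A probability measure on a Euclidean space has \emph{scale} $s>0$ if its density is
$e^{-U}$, with $U$ of class $C^2$ and $1/(2s)\preceq\nabla^2U\preceq2/s$.
\end{dfn}

If the gradient of a function is small on average at every scale, then its
Lipschitz constant matters only through a logarithm.

\begin{prp}\textsf{(Concentration scale by scale.)}\label{prp:scales}
Let $f\colon\mathcal E\to\mathbb R$ be $\ell$-Lipschitz. Suppose that
$|\int\nabla f\,\dd\nu|\le s^{-1/2}$ for every $s>0$ and every $\nu$ of scale $s$.
Then $\Prob\{|f(W)-\E f(W)|\ge x\}$ is bounded by each of
\[
C\exp\Big(-\frac{cx}{\sqrt{\CP+\log(2+\ell)}}\Big)\quad\text{and}\quad
C\exp\Big(-\frac{cx^2}{\CLS+\log(2+\ell)}\Big).
\]
\end{prp}

\begin{proof}
Let $(B_s)$ be a standard Brownian motion in $\mathcal E$, independent of $W$. For
$j\ge0$, set $s_j=2^{-j}/20$ and $Y_j=W+B_{s_j}$. Condition on $Y_0,\dots,Y_j$,
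with $Y_j=y$. The law $\nu_{j,y}$ of $W$ then has density proportional to
$\exp(-V(w)-|w-y|^2/2s_j)$, so it has scale $s_j$. Moreover, $Y_{j+1}$ is the sum
of $(W+y)/2$ and of an independent Gaussian vector with covariance $s_j/4$. Its
conditional law thus has logarithmic Sobolev constant at most $s_j$.

For a Lipschitz function $g$, put $g_j(y)=\int g\,\dd\nu_{j,y}$. The martingale
$g_j(Y_j)$ converges to $g(W)$ in $L^2$. Since
$\nabla g_j(y)=\Cov_{\nu_{j,y}}(g,w)/s_j$, the Poincar\'e inequality gives
$\Lip g_j\le2\Lip g$. In particular $\ell_j:=\Lip f_j\le2\ell$, and
$\Lambda:=\sup_j\sqrt{s_j}\,\ell_j$ is finite. Integration by parts yields
\[
\nabla f_j(y)=\int\nabla f\,\dd\nu_{j,y}-\Cov_{\nu_{j,y}}(f,\nabla V).
\]
For a unit vector $e$, the function $g=\partial_eV$ is $1$-Lipschitz. Expand its
covariance with $f$ along the two martingales, and apply the conditional
Poincar\'e inequality to each increment:
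\[
|\Cov_{\nu_{j,y}}(f,g)|\le\sum_{i\ge j}2s_i\ell_{i+1}\le10\Lambda\sqrt{s_j}.
\]
Hence $\Lambda\le1+10s_0\Lambda$, that is, $\Lambda\le2$.

By Theorem~\ref{thm:classical}, the increment $f_{j+1}(Y_{j+1})-f_j(Y_j)$ is
conditionally sub-Gaussian with variance factor
$s_j\ell_{j+1}^2\le\min(8,4\ell^2s_j)$. So $f(W)-f_0(Y_0)$ is sub-Gaussian with
variance factor $C\log(2+\ell)$. Finally, $\ell_0\le C$ and the constants of $Y_0$
are at most $\CP+s_0$ and $\CLS+s_0$. Apply Theorem~\ref{thm:classical} to
$f_0(Y_0)$.
\end{proof}

\begin{dfn}\textsf{(Pencils.)}
A \emph{pencil} of size $d$ is a matrix
\[
L=A+\sum_{j=1}^ma_j\otimes W_j
\]
acting on $\C^d\otimes\C^n$, where $A$ and the $a_j$ are deterministic Hermitian
matrices of sizes $dn$ and $d$. Its number of positive eigenvalues is $N_L$.
\end{dfn}

\begin{lem}\textsf{(Linearization.)}\label{lem:lin}
For each self-adjoint polynomial $P$ and each $t$, there is a pencil $L$ with
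$N_L=N(t)+(d-1)n/2$. Its size $d$ is bounded in terms of the degree and the number
of words of $P$. If the $D_i$ are scalars, then $A=a_0\otimes I$.
\end{lem}

\begin{proof}
A product $Y_1\cdots Y_p$ is the upper right block of the inverse of the block
matrix with $I$ on the diagonal and $-Y_1,\dots,-Y_p$ just above it. Taking a
direct sum over words, we get $P/2=u^*J^{-1}u'$. Here $u,u'$ have blocks $0$ or
$I$, the matrix $J$ is unipotent, and each block of $J$ is deterministic or equal
to some $-W_j$. Set
\[
L=\begin{pmatrix}-t&u^*&u'^*\\u&0&-J^*\\u'&-J&0\end{pmatrix}.
\]
The lower right $2\times2$ block is invertible and has a symmetric spectrum. Its
Schur complement is $P-t$. Sylvester's law of inertia gives the result.
\end{proof}

Let $\tr_n$ and $\tr_d$ be the partial traces over $\C^n$ and $\C^d$. With a
pencil $L$ we associate
\[
G=(L-\ii)^{-1},\quad R=\im G=(1+L^2)^{-1},\quad T=\tr_nR,\quad F=\tr h(L),
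\]
where $h(x)=\frac12+\frac12x(1+x^2)^{-1/2}$. Thus $F$ is a smooth version of
$N_L$, while the $d\times d$ matrix $T$ records the eigenvalues of $L$ near zero.
Both $|h-\one_{(0,\infty)}|$ and $|h'|$ are at most $\frac12(1+x^2)^{-1}$. In
particular,
\begin{equation}\label{eq:FN}
|F-N_L|\le\tfrac12\tr T .
\end{equation}
Given a number $q\ge32d$, we write $\Delta=\|T-q\|$. We will show that $T$ and $F$
have small gradients on average over the event $\{\Delta\le q/2\}$. The randomness
enters through the next lemma.

\begin{lem}\textsf{(Small balls.)}\label{lem:small}
Let $x$ be a centered random vector in $\mathbb F^p$ whose law has scale $s$. Let
$0\preceq K\preceq1$ act on $\C^d\otimes\C^p$, with
$q/4\preceq\tr_pK\preceq2q$. Then $Z=(I\otimes x)^*K(I\otimes x)$ satisfies
$\E\|Z^{-1}\|\le C/(sq)$.
\end{lem}

\begin{proof}
Fix a unit vector $\xi\in\C^d$. Then $u=\langle\xi,Z\xi\rangle$ is a real
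quadratic form in $x$, with eigenvalues in $[0,1]$ and trace at least $q/4$. Tilt
the law of $x$ by $e^{-\theta u}$, $\theta\ge0$. The new potential has Hessian at
most $2/s+2\theta$, so by the Cram\'er--Rao inequality the new covariance is at
least $(2/s+2\theta)^{-1}$. Therefore
\[
-\frac{\dd}{\dd\theta}\log\E e^{-\theta u}\ge\frac{qs}{8(1+s\theta)},
\qquad\text{and so}\qquad\E e^{-\theta u}\le(1+s\theta)^{-q/8}.
\]
Integrating against $\theta^{2d-1}\dd\theta/(2d-1)!$ and using $q\ge32d$, we get
$\E u^{-2d}\le(16/sq)^{2d}$. Now $1/\det Z$ is the average of
$\langle\xi,Z\xi\rangle^{-d}$ over the unit sphere of $\C^d$. Hence
$\E(\det Z)^{-2}\le(16/sq)^{2d}$.

The function $\sqrt{\tr Z}$ is $\sqrt d$-Lipschitz in $x$, and $\E\tr Z\le Csq$.
By Theorem~\ref{thm:classical}, $\E(\tr Z)^{2d-2}\le C(sq)^{2d-2}$. Conclude with
$\|Z^{-1}\|\le(\tr Z)^{d-1}/\det Z$ and the Cauchy--Schwarz inequality.
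\end{proof}

We will also need the following inequality, which reduces to the case $Q=1$ by
congruence. If $H$ is Hermitian and $Q\succ0$, then
\begin{equation}\label{eq:imag}
\im(H-\ii Q)^{-1}\preceq Q^{-1}.
\end{equation}

\begin{prp}\textsf{(Delocalization.)}\label{prp:deloc}
For every $\nu$ of scale $s$ on $\mathcal E$, every unit vector
$\varphi\in\mathbb F^n$ and every $j\le m$,
\[
\int\one_{\{\Delta\le q/2\}}\tr\big[R\,(a_j^2\otimes\varphi\varphi^*)\big]\,\dd\nu
\le\frac C{sq}.
\]
\end{prp}

\begin{proof}
Consider the subspace of $\mathcal E$ formed by the matrices
$x\varphi^*+\varphi x^*$, $x\perp\varphi$, placed in the $j$th position. Condition
on the component orthogonal to this subspace. The conditional law of $x$ has scale
$s/2$. Let $\bar x$ be $x$ minus its conditional mean.

Split $\C^d\otimes\C^n$ into $\C^d\otimes\varphi$ and $\C^d\otimes\varphi^\perp$.
The compression $L'$ of $L$ to the second space is fixed by the conditioning. The
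off-diagonal block of $L$ is $Y=Y_0+(I\otimes\bar x)a_j$, where $Y_0$ is fixed too.
Put $G'=(L'-\ii)^{-1}$ and $R'=\im G'$. Let $\Pi$ be the orthogonal projection
whose kernel is the range of $R'^{1/2}Y_0$, and set
\[
K=R'^{1/2}\Pi R'^{1/2},\qquad Z=(I\otimes\bar x)^*K(I\otimes\bar x).
\]
Then $Y^*R'Y\succeq Y^*KY=a_jZa_j$. By Schur's formula and \eqref{eq:imag}, the
first diagonal block of $R$ is at most $(1+Y^*R'Y)^{-1}$. Hence
\[
\tr\big[R\,(a_j^2\otimes\varphi\varphi^*)\big]
\le\tr\big[a_j(1+a_jZa_j)^{-1}a_j\big]\le d\,\|Z^{-1}\|.
\]
The matrices $G-(0\oplus G')$ and $R'-K$ have rank at most $d$. So
$R-(0\oplus K)$ has rank at most $3d$ and norm at most $1$, and
$\|T-\tr_{n-1}K\|\le3d$. Thus $\Delta\le q/2$ implies
$q/4\preceq\tr_{n-1}K\preceq2q$. This last event is determined by the
conditioning, and Lemma~\ref{lem:small} applies on it.
\end{proof}

Set $v=\log n+\CP$ and $v'=\log n+\CLS$.

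\begin{prp}\textsf{(Truncated statistics.)}\label{prp:trunc}
Suppose that $\Prob\{\Delta\le q/2\}\ge1/2$. Let $f=\chi(T,F)$, where $\chi$ is
$1$-Lipschitz and is constant on the set $\{(T,F):\|T-q\|\ge q/2\}$. Then
\[
\Prob\{|f-\E f|\ge x\}\le C\min\big(e^{-cx/\sqrt v},\,e^{-cx^2/v'}\big).
\]
\end{prp}

\begin{proof}
Let $B\in\mathcal E$ and $\dot L=\sum_ja_j\otimes B_j$. In the direction $B$, we
have $\partial_BT=-\tr_n\im(G\dot LG)$ and $\partial_BF=\tr(h'(L)\dot L)$. Both
are bounded in norm by $(\tr T)^{1/2}\|R^{1/2}\dot L\|_2$. So, almost everywhere,
\begin{equation}\label{eq:grad}
|\partial_Bf|^2\le Cq\,\one_{\{\Delta\le q/2\}}
\sum_j\tr\big[R\,(a_j^2\otimes B_j^2)\big].
\end{equation}
Diagonalize each $B_j$ and apply Proposition~\ref{prp:deloc} to its eigenvectors.
This gives $|\int\nabla f\,\dd\nu|\le Cs^{-1/2}$ for every $\nu$ of scale $s$.

It remains to bound $\Lip f$. The law of $W$ is a mixture of the measures
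$\nu_{0,y}$, which have scale $1/20$. Summing Proposition~\ref{prp:deloc} over an
orthonormal basis, we get
\[
\frac q4\,\|a_j\|_2^2\le\E\big[\one_{\{\Delta\le q/2\}}\tr(Ta_j^2)\big]
\le\frac{Cn}q .
\]
Since $R\preceq1$, \eqref{eq:grad} now shows that $\Lip f\le C\sqrt n$. Apply
Proposition~\ref{prp:scales} to $f/C$.
\end{proof}

For a given pencil, $T$ need not be close to a scalar. However, for any
$d\times d$ matrix $\eta\succ0$, the pencil
\[
L_\eta=(\eta^{-1/2}\otimes I)\,L\,(\eta^{-1/2}\otimes I)
\]
has as many positive eigenvalues as $L$. Let $T_\eta$ be its matrix $T$.

\begin{lem}\textsf{(Balancing.)}\label{lem:balance}
If $\E\log|\det L|>-\infty$, there is a continuous path of deterministic matrices
$\eta_q\succ0$, $1\le q\le n-1$, such that $\|\E T_{\eta_q}-q\|\le1$.
\end{lem}

\begin{proof}
Consider
\[
\Phi_q(\eta)=\E\log\det(1+L_\eta^2)+2(n-q)\log\det\eta+\log\tr(\eta+\eta^{-1}).
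\]
The first term is non-negative, and it is at least
$2\E\log|\det L|-2n\log\det\eta$. So the first two terms add up to at least
$2(1-q/n)\E\log|\det L|$. The third term has compact sublevel sets. Hence
minimizers exist, and they stay in a compact set as $q$ varies.

Any two distinct positive matrices lie on a curve $\eta(t)=ge^{tH}g^*$, with $g$
invertible and $H\ne0$ real diagonal. The matrix $L_{\eta(t)}$ is unitarily
conjugate to $e^{-tH/2}g^{-1}L(g^*)^{-1}e^{-tH/2}$, where the factors $\otimes I$
are omitted. By the Cauchy--Binet formula, $\det(1+X^2)$ is the sum of the squared
moduli of all minors of a Hermitian matrix $X$. So $\det(1+L_{\eta(t)}^2)$ is a
non-negative combination of exponentials in $t$, and it is log-convex. Likewise,
$\tr(\eta(t)+\eta(t)^{-1})$ is strictly log-convex, while $\log\det\eta(t)$ is
affine. The minimizer $\eta_q$ is therefore unique, and hence continuous in $q$.

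At $\eta=\eta_q$, differentiate along $\eta^{1/2}e^{tH}\eta^{1/2}$ for an
arbitrary Hermitian $H$. The first term has derivative $-2\tr[H(n-\E T_\eta)]$.
Thus
\[
2(\E T_\eta-q)+\frac{\eta-\eta^{-1}}{\tr(\eta+\eta^{-1})}=0 .\qedhere
\]
\end{proof}

A continuity argument along this path turns balance in expectation into balance
with high probability. This leads to our main result.

\begin{thm}\textsf{(Concentration of the inertia.)}\label{thm:pencil}
Let $W$ have density $e^{-V}$ on $\mathcal E$, with $V$ of class $C^2$ and
$\|\nabla^2V\|\le\beta$. For every pencil $L$ of size $d$ and every $x>0$,
\begin{align*}
\Var N_L&\le C(\log n+\beta\CP),\\
\Prob\{|N_L-\E N_L|\ge x\}&\le2\exp\Big(-\frac{x^2}{C(\log n+\beta\CLS)}\Big),
\end{align*}
where $C$ depends only on $d$ and $m$.
\end{thm}

\begin{proof}
By Fubini's theorem, $\E\log|\det(L-\delta)|>-\infty$ for almost every
$\delta\in(0,1)$. Also $N_{L-\delta}\to N_L$ pointwise as $\delta\downarrow0$. It
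is thus enough to treat pencils to which Lemma~\ref{lem:balance} applies.

Let $\Gamma\le dn$ be the supremum of the standard deviation of $N_L$ over all
pencils of size $d$, the law of $W$ being fixed. For any pencil,
\[
\tr T=\int_0^\infty(N_{L+r}-N_{L-r})\frac{2r\,\dd r}{(1+r^2)^2},
\qquad\text{so}\qquad\Var(\tr T)\le4\Gamma^2 .
\]
Set $q_0=\varepsilon\Gamma+b\sqrt v$. We will choose $\varepsilon\in(0,1)$ in
terms of $d$ and $m$, and then take $b$ large in terms of $\varepsilon,d,m$. The
constants $c,C$ below depend on neither $\varepsilon$ nor $b$. For
$q\in[q_0,n-1]$, let $T,F,\Delta$ refer to the pencil $L_{\eta_q}$. Fix a
$4$-Lipschitz function $\psi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$
and to $0$ on $[1/2,\infty)$.

\smallskip
\emph{Step 1: the function $g(q)=\E\min(\Delta/q,1/2)$ is at most $1/16$ on
$[q_0,n-1]$.}
Assume that this interval is not empty. At $q=n-1$, the bound $T\preceq n$ gives
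$\Delta\le1+\tr(n-T)$, so $\E\Delta\le1+2d$. Hence $g(n-1)\le1/16$ for large $b$.
As $g$ is continuous, it suffices to show that $g(q)\le1/8$ implies
$g(q)\le1/16$.

If $g(q)\le1/8$, then $\Prob\{\Delta\ge q/2\}\le1/4$, and
Proposition~\ref{prp:trunc} is available. Applied to $\min(\Delta,q/2)$, whose
mean is at most $q/8$, it gives
\begin{equation}\label{eq:Delta}
\Prob\{\Delta>q/4\}\le C\min\big(e^{-cq/\sqrt v},\,e^{-cq^2/v'}\big)\le Ce^{-cb}.
\end{equation}
The entries of $\Theta=\psi(\Delta/q)(T-q)$ are $C$-Lipschitz functions of $T$
that vanish when $\Delta\ge q/2$. So the same proposition gives
$\E\|\Theta-\E\Theta\|\le C\sqrt v$. Since $\Delta\le q+\tr T$, we have
$(\E\Delta^2)^{1/2}\le C(q+\Gamma)\le Cq/\varepsilon$. By \eqref{eq:Delta},
\[
\E\|T-q-\Theta\|\le\E\big[\Delta\one_{\{\Delta>q/4\}}\big]
\le Cq\varepsilon^{-1}e^{-cb}.
\]
Together with $\|\E T-q\|\le1$, these bounds yield
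\[
\E\Delta\le1+C\sqrt v+Cq\varepsilon^{-1}e^{-cb}.
\]
This is at most $q/16$ when $b$ is large enough.

\smallskip
\emph{Step 2: tails.}
Let $N_*$ be a median of $N_L$. For $q\in[q_0,n-1]$, put
\[
f=\psi(\Delta/q)\,\min\big((F-N_*)_+,\,2dq\big).
\]
By Step 1, Proposition~\ref{prp:trunc} applies to $f/C$. Where
$\psi(\Delta/q)>0$, \eqref{eq:FN} gives $|F-N_L|\le dq$. So $f\le dq$ on the event
$\{N_L\le N_*\}$, which has probability at least $1/2$. On the other hand $f=2dq$
on $\{N_L>N_*+3dq,\ \Delta\le q/4\}$. Concentration of $f$ and \eqref{eq:Delta}
therefore control the upper tail of $N_L$. The lower tail is symmetric, and we
obtain
\begin{equation}\label{eq:tail}
\Prob\{|N_L-N_*|>3dq\}\le C\min\big(e^{-cq/\sqrt v},\,e^{-cq^2/v'}\big)
\qquad(q\ge q_0).
\end{equation}
For $q>n-1$ this holds because the event is empty.

\smallskip
\emph{Step 3: the size of $\Gamma$.}
Integrate \eqref{eq:tail} and take the supremum over pencils. We get
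\[
\Gamma\le C_1(q_0+\sqrt v)=C_1\varepsilon\Gamma+C_1(b+1)\sqrt v,
\]
where $C_1\ge1$ depends only on $d$ and $m$. With $\varepsilon=1/(2C_1)$, this is
the variance bound. It also shows that $q_0$ is at most a constant times
$\sqrt v\le\sqrt{v'}$. So the Gaussian bound in \eqref{eq:tail} extends to all
$q>0$ after a change of constants. Since $|\E N_L-N_*|\le\Gamma$, the median may
be replaced by the mean.
\end{proof}

To return to order statistics, define the expected quantiles
$\gamma(r)=\inf\{t:\E N(t)\le r\}\in[-\infty,\infty]$.

\begin{thm}\textsf{(Order statistics of the spectrum.)}\label{thm:order}
Let $W$ be as in Theorem~\ref{thm:pencil} and let $P$ be a self-adjoint
polynomial. Then \eqref{eq:main} holds for all $t$. Moreover, with
$v'=\log n+\beta\CLS$, for all $1\le k\le n$ and $x>0$,
\begin{align*}
\Prob\big\{\lambda_{(k)}\notin[\gamma(k+x),\gamma(k-x)]\big\}&\le4e^{-x^2/(Cv')},\\
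\Prob\Big\{\sup_t|N(t)-\E N(t)|>1+x\Big\}&\le4n\,e^{-x^2/(Cv')}.
\end{align*}
The constant $C$ depends only on $m$, the degree of $P$ and its number of words.
\end{thm}

\begin{proof}
Lemma~\ref{lem:lin} and Theorem~\ref{thm:pencil} give \eqref{eq:main}. Applied to
$-P$, they give the same bounds for the left limits $N(t-)$. If
$\lambda_{(k)}>t=\gamma(k-x)$, then $N(t)\ge k\ge\E N(t)+x$. If
$\lambda_{(k)}<t=\gamma(k+x)$, then $N(t-)<k\le\E N(t-)-x$. This proves the first
inequality. For the second, take a union bound over $N(\gamma(i))$ and
$N(\gamma(i)-)$ for $1\le i\le n-1$, and use monotonicity between these points.
\end{proof}

\section{Asymptotic assessment}\label{sec:assess}

The \textsf{GUE} has $\beta\CP=\beta\CLS=1$. In the bulk of its spectrum,
$\Var N(t)\sim(\log n)/(2\pi^2)$ and $N(t)$ is asymptotically Gaussian \cite{Gus}.
The supremum of $|N(t)-\E N(t)|$ has order $\log n$ \cite{CFLW}. Thus the variance
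bound, the sub-Gaussian variance factor and the uniform bound in
Theorem~\ref{thm:order} all have the best possible order in $n$.

The term $\beta\CP$ is needed as well. Add $g\sqrt{\kappa/n}\,I$ to a \textsf{GUE}
matrix with entries of unit variance, where $g$ is an independent standard
Gaussian variable. Then $\beta=1$ and $\CP=1+\kappa$. By
Proposition~\ref{prp:bias} below, $\E[N(0)\mid g]$ is, up to $O(\sqrt{\log n})$,
$n$ times the semicircular measure of $(-g\sqrt\kappa/n,\infty)$. Hence
$\Var N(0)\ge c\kappa$ for $C\log n\le\kappa\le n^2$.

Nor can the bound on the Hessian be dropped. Take a diagonal matrix of independent
standard Gaussian variables, and add a vanishingly small multiple of a
\textsf{GUE} matrix. Then $\CLS\to1$ while $\Var N(0)\to n/4$. This limit is the
independent sample studied in \cite{BT}.

At extreme ranks our bounds are not sharp. For a \textsf{GUE} matrix with limiting
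spectrum $[-2,2]$, they control the downward deviations of $\lambda_{(1)}$ at
scale $n^{-2/3}(\log n)^{1/3}$, whereas the true scale is $n^{-2/3}$. They say
nothing useful about its upward deviations. We do not know whether $\log n$ can be
replaced by $\log(2+\E N(t))$ in the variance bound.

\section{Order statistics of Gaussian spectra}\label{sec:gauss}

In this section $W_1,\dots,W_m$ are independent \textsf{GUE} matrices with entries
of unit variance. Let $\mathsf s_1,\dots,\mathsf s_m$ be free standard
semicircular elements in a tracial von Neumann algebra $(\mathcal A,\tau)$. We
equip $M_d(\C)\otimes\mathcal A$ with the trace $\Tr=\tr\otimes\,n\tau$. The next
proposition compares a pencil with its free counterpart. It is proved in
Appendix~\ref{app}.

\begin{prp}\label{prp:bias}
Let $a_0,\dots,a_m$ be Hermitian $d\times d$ matrices, and set
\[
L=a_0\otimes I+\sum_ja_j\otimes W_j,\qquad
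\mathcal L=a_0\otimes1+\sqrt n\sum_ja_j\otimes\mathsf s_j .
\]
Then $|\E N_L-\Tr\one_{(0,\infty)}(\mathcal L)|\le C\sqrt{\log n}$, where $C$
depends only on $d$ and $m$.
\end{prp}

Sylvester's law of inertia holds in this setting. Indeed,
$\Tr\one_{(0,\infty)}(\mathcal L)$ is the largest trace of a projection on whose
range the quadratic form of $\mathcal L$ is positive away from $0$. An invertible
element maps the range of a projection onto the range of an equivalent one.

\begin{thm}\textsf{(Polynomials in GUE matrices.)}\label{thm:gue}
Let $P=P^*$ be a non-commutative polynomial with complex coefficients, and let
$\mu_P$ be the distribution of $P(\mathsf s_1,\dots,\mathsf s_m)$. Let $N(t)$
count the eigenvalues of $P(W/\sqrt n)$ that exceed $t$. For all $t$ and $x>0$,
\[
\Prob\big\{|N(t)-n\mu_P((t,\infty))|\ge x\big\}
\le2\exp\Big(-\frac{x^2}{C\log n}\Big).
\]
The two displayed inequalities of Theorem~\ref{thm:order} hold with
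$n\mu_P((t,\infty))$ in place of $\E N(t)$, including in the definition of
$\gamma$. In particular,
\[
\E\sup_t\Big|\frac{N(t)}n-\mu_P((t,\infty))\Big|\le\frac{C\log n}n .
\]
The constant $C$ depends only on $m$ and on the degree of $P$.
\end{thm}

\begin{proof}
The proof of Lemma~\ref{lem:lin} also applies to the $\mathsf s_j$. It gives
\[
\Tr\one_{(0,\infty)}(\mathcal L)=n\mu_P((t,\infty))+(d-1)n/2 .
\]
By Proposition~\ref{prp:bias}, $|\E N(t)-n\mu_P((t,\infty))|\le C\sqrt{\log n}$.
This shift is absorbed by the constant in \eqref{eq:main}. The rest follows as in
the proof of Theorem~\ref{thm:order}.
\end{proof}

Suppose for instance that $\mu_P$ has a density bounded below by $\rho>0$ within a
fixed distance $\delta$ of its quantile $\gamma(k)$. Then
$|\gamma(k\pm x)-\gamma(k)|\le x/(n\rho)$ for $x<n\rho\delta$. Larger deviations
have probability at most $4\exp(-c\rho^2\delta^2n^2/\log n)$, and
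$\E\|P(W/\sqrt n)\|^4$ is bounded in $n$. So, for $n$ large in terms of
$P,\rho,\delta$,
\[
\E\big[(\lambda_{(k)}-\gamma(k))^2\big]\le\frac{C\log n}{\rho^2n^2}.
\]
This extends the bulk variance bound for the \textsf{GUE} \cite{Dal} to every
polynomial.

\appendix
\section{Proof of Proposition~\ref{prp:bias}}\label{app}

We balance the free pencil, and then run a matrix-valued version of the random
characteristics of von Soosten and Warzel \cite{SW}. Let $q=b\sqrt{\log n}$, with
$b$ large in terms of $d$ and $m$. We may assume that $4\le q\le n-1$, since the
claim is trivial when $q>n-1$. A $d\times d$ matrix $Z$ is identified with
$Z\otimes I$. Set $S(X)=\sum_{j\ge1}a_jXa_j$ and $\sigma=S(I)$.

\subsection*{The free pencil}
As in the proof of Theorem~\ref{thm:pencil}, a small shift of $a_0$ lets us assume
that $\Tr\log|\mathcal L|>-\infty$. In the proof of Lemma~\ref{lem:balance},
replace $\E\log\det$ by $\Tr\log$. The existence of a minimizer and the
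first-order condition are unchanged, because the Fuglede--Kadison determinant is
multiplicative. For $\im Z\succ0$, put
\[
M(Z)=(\mathrm{id}\otimes n\tau)\big[(\mathcal L-Z)^{-1}\big],\qquad
\Lambda(Z)=\Tr\log(\mathcal L-Z),
\]
with the principal logarithm. After applying the same congruence to $L$ and
$\mathcal L$, we may thus assume that $M:=M(\ii)$ satisfies $\|\im M-q\|\le1$.

The function $M(Z)$ solves the Dyson equation
$M(Z)=n\,(a_0-Z-S(M(Z)))^{-1}$; see \cite{HT}. Consequently
\begin{equation}\label{eq:logdet}
\Lambda(Z)=n\tr\log\big(a_0-Z-S(M(Z))\big)+\tfrac12\tr\big[M(Z)S(M(Z))\big].
\end{equation}
Indeed, both sides have differential $-\tr[M(Z)\,\dd Z]$, and their difference
vanishes as $Z=\ii y\to\ii\infty$. Put $\omega=\ii+S(M)$. By \eqref{eq:imag},
$\im M\preceq n(\im\omega)^{-1}$. So $q\sigma/2\preceq\im\omega\preceq2n/q$, and
in particular $q\sigma\preceq n$.

\subsection*{The characteristic}
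Let $L_t$, $0\le t\le1$, be the pencil evaluated on a standard Brownian motion in
$\mathcal E$ started at $0$. Then $L_1$ has the law of $L$. Define $Z_t$ by
\[
Z_0=\omega,\qquad\dd Z_t=-S(M_t)\,\dd t,\qquad M_t=\tr_nG_t,\qquad
G_t=(L_t-Z_t)^{-1}.
\]
The Dyson equation says that $M_0=M$. For any matrix $X$, we have
$\dd L_t\,X\,\dd L_t=S(\tr_nX)\,\dd t$. It\^o's formula therefore gives
$\dd G_t=-G_t\,\dd L_t\,G_t$ and
\begin{equation}\label{eq:ito}
\dd\tr\log(L_t-Z_t)=\tr(G_t\,\dd L_t)+\tfrac12\tr[M_tS(M_t)]\,\dd t .
\end{equation}
The processes
\[
\delta_t=M_t-M,\qquad E_t=Z_t-\ii-(1-t)S(M_t)
\]
are local martingales started at $0$, with $\dd E_t=-(1-t)S(\dd M_t)$.

Let $\theta$ be the first time at which $\|\delta_t\|=q/4$, $\|E_t\|=1/2$ or
$t=1$. Write $\eta_t=\im Z_t$ and $r_t=1-t+1/n$. For $t\le\theta$ we have
$q/2\preceq\im M_t\preceq2q$, so $2\eta_t\succeq1+(1-t)q\sigma$. Since
$q\sigma\preceq n$,
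\begin{equation}\label{eq:eta}
\eta_t\succeq\tfrac12,\qquad\eta_t\succeq\tfrac12qr_t\sigma .
\end{equation}
In particular, the solution exists up to time $\theta$.

\subsection*{Quadratic variations}
The real and imaginary parts of $\tr(Y\,\dd L_t)$ have total quadratic variation
$\sum_j\|\tr_d(Ya_j)\|_2^2\,\dd t$. The partial trace $\tr_d$ is invariant under
conjugation by $\eta_t^{1/2}$, so this rate is at most
$d\sum_j\|\eta_t^{1/2}Ya_j\eta_t^{-1/2}\|_2^2$. For $Y=G_t$, the identity
$G_t^*\eta_tG_t=\im G_t$ and \eqref{eq:eta} give
\[
\sum_j\|\eta_t^{1/2}G_ta_j\eta_t^{-1/2}\|_2^2
=\tr\big[\eta_t^{-1}S(\im M_t)\big]\le\frac{4d}{r_t}.
\]
For a $d\times d$ matrix $X$, we have $\tr(X\,\dd M_t)=-\tr(G_tXG_t\,\dd L_t)$. As
$\|\eta_t^{1/2}G_t\eta_t^{1/2}\|\le1$, its rate is at most
$C\|\eta_t^{-1/2}X\eta_t^{-1/2}\|^2/r_t$.

Let $H$ be Hermitian with $\|H\|\le1$, so that
$-\sigma\preceq S(H)\preceq\sigma$. Take for $X$ the matrices $H$, $(1-t)S(H)$ and
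$H\sigma^{1/2}$. By \eqref{eq:eta}, the factor
$\|\eta_t^{-1/2}X\eta_t^{-1/2}\|^2$ is at most $4$, $4/q^2$ and $4/(qr_t)$
respectively. Integrating in time, we obtain
\begin{gather*}
\E\Big|\int_0^\theta\tr(G_t\,\dd L_t)\Big|^2+\E\|\delta_\theta\|^2
+q^2\,\E\|E_\theta\|^2\le C\log n,\\
\E\|\sigma^{1/2}\delta_{t\wedge\theta}\|_2^2\le\frac C{qr_t}.
\end{gather*}
Since $|\tr[\delta_tS(\delta_t)]|\le\|\sigma^{1/2}\delta_t\|_2^2$, we also have
\[
\E\int_0^\theta|\tr[\delta_tS(\delta_t)]|\,\dd t\le\frac{C\log n}q .
\]
For large $b$, the following therefore holds with probability at least $1/2$: we
have $\theta=1$, and both $\int_0^1\tr(G_t\,\dd L_t)$ and
$\int_0^1\tr[\delta_tS(\delta_t)]\,\dd t$ have modulus at most $q$. We work on
this event.

\subsection*{Conclusion}
We have $Z_1=\ii+E_1$ and $E_1=-\int_0^1S(\delta_t)\,\dd t$. Substitute
$M_t=M+\delta_t$ in \eqref{eq:ito}, integrate, and use \eqref{eq:logdet}:
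\[
\tr\log(L_1-Z_1)=\Lambda(\ii)-\tr(ME_1)+O(q).
\]
Let $Z$ lie on the segment from $\ii$ to $Z_1$. Then $\im Z\succeq1/2$ and
$\|Z-Z_1\|\le1/2$. The resolvent identity gives
$\|(L_1-Z)^{-1}\|_2\le2\|G_1\|_2$, and $\|G_1\|_2^2\le2\tr\im M_1\le4dq$. A second
use of the resolvent identity shows that $\tr_n(L_1-Z)^{-1}=M+O(q)$. Integrating
along the segment cancels the term $\tr(ME_1)$, and we get
\[
\tr\log(L_1-\ii)=\Lambda(\ii)+O(q),\qquad\tr(L_1-\ii)^{-1}=\tr M+O(q).
\]
Finally, the function
\[
x\mapsto1+\frac1\pi\im\log(x-\ii)+\frac1\pi\re\frac1{x-\ii}
\]
differs from $\one_{(0,\infty)}$ by at most $C/(1+x^2)$. Both
$\tr(1+L_1^2)^{-1}$ and $\Tr(1+\mathcal L^2)^{-1}$ are $O(q)$. Hence
$|N_L-\Tr\one_{(0,\infty)}(\mathcal L)|\le Cq$ with probability at least $1/2$.
Since $\Var N_L\le C\log n$ by Theorem~\ref{thm:pencil}, the proposition follows.
\qed

\end{document}
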